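\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Meta}{\mathsf{ALG}_{\mathsf{Bucket}}}
\newenvironment{proofof}[1]{\smallskip\noindent{\bf Proof of #1.}}{\hspace*{\fill}$\Box$\par\medskip}

\title{Polylogarithmic Competitive Ratios for\\ Non-Clairvoyant Weighted Flow Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the weighted flow time problem, $n$ jobs arrive over time at a single preemptive machine, and the goal is to minimize the weighted sum of the times they spend in the system. An online algorithm is \emph{non-clairvoyant} if it learns the size of a job only by finishing it. With unit weights, the best randomized competitive ratio is $\Theta(\log n)$. With general weights, to our knowledge, all previous guarantees either need a faster machine than the optimum's or are polynomial in a parameter of the instance.

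We give the first polylogarithmic guarantees without extra speed. If the sizes lie in $[1,P]$, our randomized algorithm is $O(\log n\cdot\log(nP))$-competitive, and it knows neither $n$ nor $P$. If an upper bound $N$ on $n$ is given, a variant is $O(\log^4N)$-competitive, however large the sizes and weights are.

Our techniques adapt the ``repetitions'' and ``critical scaling'' that Jiang, Li, Liu and Singla developed for stochastic $k$-TSP. We truncate jobs at every scale, and we let a light job overtake a heavy one only after many jobs have been held back at the light job's scale. The unknown work in such a group is large with high probability. At a critical scale, it exceeds all the time that the optimum can gain by postponing light jobs.
\end{abstract}

\section{Introduction}

Picture a mechanic who receives broken machines throughout the day. Each owner says what an hour of waiting costs them, but nobody knows how long a repair will take until it is over. An expensive machine is on the bench, and cheap ones are piling up at the door. When should the mechanic turn to the pile? This is the \emph{weighted flow time} problem. Formally, job $j$ has a release time $r_j$, a weight $w_j$ and a size $p_j$. One machine processes the jobs preemptively, and we minimize $\sum_j w_j(C_j-r_j)$, where $C_j$ is the completion time of $j$.

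The mechanic faces two difficulties, and each has been studied at length in isolation. The first is that the sizes are unknown. For unit weights, Motwani, Phillips and Torng~\cite{MPT94} proved lower bounds of $\Omega(n^{1/3})$ on the deterministic and $\Omega(\log n)$ on the randomized competitive ratio. Kalyanasundaram and Pruhs~\cite{KP03} introduced the Randomized Multilevel Feedback algorithm (RMLF) and obtained $O(\log n\log\log n)$. Becchetti and Leonardi~\cite{BL04} then reached the optimal $O(\log n)$.

The second difficulty is the weights. When sizes are revealed on arrival, Chekuri, Khanna and Zhu~\cite{CKZ01} obtained $O(\log^2P)$, Bansal and Dhamdhere~\cite{BD07} obtained $O(\log W)$, and Azar and Touitou~\cite{AT18} obtained $O(\log P)$. Here $P$ and $W$ bound the ratio between two sizes and between two weights. A constant ratio is impossible~\cite{BC09}, even with randomization~\cite{Lin26}.

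When both difficulties are present, good guarantees have relied on giving the algorithm a faster machine than the optimum~\cite{KC03,BD07,IKMP14}; see~\cite{GKLSY26} for a recent overview. At equal speed, the only bounds we know of are polynomial in $n$, $P$ or $W$. For instance, Round Robin is $n$-competitive, and RMLF with the weights ignored is $O(W\log n)$-competitive. This leaves a basic question: \emph{does non-clairvoyant weighted flow time admit a polylogarithmic competitive ratio without extra speed?} We show that it does.

We next state the problem and our two results, and then describe the techniques and related work.

\subsection{Scheduling with No Advance Information}

\noindent\textbf{Non-Clairvoyant Weighted Flow Time:} An oblivious adversary fixes $n\ge2$ jobs with release times $r_j\ge0$, weights $w_j>0$ and sizes $p_j\in[1,P]$. The algorithm learns of job $j$ and its weight at time $r_j$, and it learns $p_j$ when $j$ completes. It is \emph{$\alpha$-competitive} if its expected cost is at most $\alpha\cdot\OPT$, where $\OPT$ is the cost of the best schedule that knows the whole input.

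\begin{theorem}\label{thm:main}
There is a randomized $O(\log n\cdot\log(nP))$-competitive non-clairvoyant algorithm for weighted flow time. It needs no knowledge of $n$, $P$ or the range of the weights.
\end{theorem}

For polynomially bounded sizes the ratio is $O(\log^2n)$, for arbitrary weights. The guarantee is also local: it bounds the weight of the unfinished jobs at every point in time.

The difficulty is that a small mistake can be made permanent. Suppose we delay a heavy job slightly in favor of a light one. The adversary can then release a stream of tiny jobs that fills the machine, during which we carry the heavy job and the optimum carries the light one. Always preferring heavy jobs fails as well, because light jobs then accumulate without bound.

\subsection{Removing the Dependence on Job Sizes}

The $O(\log n)$ bound for unit weights does not depend on $P$. We obtain a bound of this kind when the number of jobs is known up to a polynomial.

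\begin{theorem}\label{thm:sizefree}
Given an upper bound $N\ge n$, there is a randomized $O(\log^4N)$-competitive non-clairvoyant algorithm for weighted flow time.
\end{theorem}

Both theorems hold for each fixed input, so they also apply when the sizes are random, even if their distribution is correlated and unknown. In particular, Theorem~\ref{thm:sizefree} gives an $O(\log^4n)$-approximation to the optimal adaptive policy for preemptive stochastic weighted flow time. We do not determine the optimal exponent: the best lower bound we know of is the $\Omega(\log n)$ of~\cite{MPT94}. We also leave open whether Theorem~\ref{thm:sizefree} holds without knowledge of $N$.

\subsection{High-level Techniques}

\noindent\textbf{No advance information.} Fix a time $t$. The optimum can be ahead of us at time $t$ only by leaving unfinished some jobs on which we have spent time. In effect, it pays weight to buy time. We would like to hold back a set of jobs, not much heavier than the optimum's set, whose unknown remaining work exceeds the time bought.

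Jiang, Li, Liu and Singla~\cite{JLLS20} solve a problem of this shape for stochastic $k$-TSP, where a tour chosen blindly must collect as much reward as an adaptive tour with a smaller budget. They truncate the rewards at every scale and repeat their selection with the truncation fixed, which gives concentration. They then find a critical scale at which ``rich'' scales give way to ``poor'' ones. The poor side limits what the optimum can gain, and the rich side supplies a surplus that outweighs this gain. We use the same plan, although their lemmas do not apply here, since our input has no distribution and arrives over time.

At scale $c$ we truncate job $j$ at about $w_j2^c$. We perturb the truncation points randomly, as in RMLF, so a job that survives one is likely to have an $\Omega(1/\log n)$ fraction of that amount still to do. For each weight level $i$ and scale $c$ we keep a bucket that holds weight about $2^i\log n$. A job of weight at most $2^i$ may rise above level $i$ only if this bucket is full. A full bucket contains $\Omega(\log n)$ repetitions of the same experiment, and so it hides $\Omega(2^{i+c})$ work with high probability. The critical scale is the largest one whose bucket was filled and then left alone. We have not served light jobs at larger scales, so postponing weight $\omega$ buys the optimum at most $\omega2^c$ time. It follows that $\omega=\Omega(2^i)$.

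One complication is that the random truncation points affect the timing of events, which could steer nearly finished jobs into one bucket. We therefore choose a job's next bucket \emph{before} its next truncation point has any effect.

\smallskip
\noindent\textbf{Removing the sizes.} The factor $\log(nP)$ counts the occupied scales. To reduce it, we devote a $1/\mathrm{poly}(N)$ fraction of the machine to all jobs equally, which pushes waiting jobs out of very small scales. The loss of speed costs only a constant factor. However, old jobs can now regain priority, and the optimum may have finished them long ago. We absorb this head start by spacing the weight levels a factor $\Theta(\log^2N)$ apart.

\subsection{Further Related Work}

Besides~\cite{JLLS20}, we borrow several ideas. The exponentially distributed truncation points, with a rate depending on the job's index, are due to~\cite{KP03}. Ordering jobs by attained service per unit weight appears in~\cite{BD07}. The principle that light jobs overtake a heavy one only when their total weight is large goes back to~\cite{CKZ01}, and the view of scheduling as covering the excess work in intervals is that of Bansal and Pruhs~\cite{BP14}. Removing the dependence on $P$ at a small loss was done for known sizes in~\cite{BD07,FKL19}, and Lemma~\ref{lem:slow} is in the same spirit.

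Many papers assume partial information about the sizes. Azar, Leonardi and Touitou~\cite{ALT21} treat weighted flow time when every job arrives with an estimate of its size, and their ratios are polynomial in the worst estimation error. For unit weights, see also~\cite{ALT22,GKLSY26,LSSS26}. Offline, weighted flow time has a constant-factor approximation~\cite{BGK18,FKL19} and even a PTAS~\cite{ARW23}.

\paragraph{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:approach} presents a meta-algorithm and proves the lemmas shared by both results. Sections~\ref{sec:main} and~\ref{sec:sizefree} choose its parameters to prove Theorems~\ref{thm:main} and~\ref{thm:sizefree}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schedules and Unfinished Weight}

Logarithms are to base $2$, and $x^+:=\max\{x,0\}$. We number the jobs in order of release. We round every weight up to a power of $2$, which loses a factor of at most $2$. The cost of a schedule equals the integral over time of the weight of its released, unfinished jobs. Clearly $\OPT\ge\sum_jw_jp_j$. As usual for preemptive scheduling, the machine may be shared among several jobs; only Section~\ref{sec:sizefree} uses this.

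\subsection{A Slightly Slower Machine}

Theorem~\ref{thm:sizefree} needs the following fact about offline schedules, which we prove in Appendix~\ref{app:slow}.

\begin{lemma}\label{lem:slow}
If $N\ge n\ge2$, then a machine of speed $1-1/(8N^2)$ has a schedule of cost at most $25\cdot\OPT$.
\end{lemma}

\section{Our Approach via Buckets and a Critical Scale}\label{sec:approach}

\subsection{A Meta-Algorithm}

The meta-algorithm $\Meta$ (Algorithm~\ref{alg:meta}) has four parameters: a speed $v\le1$, a level ratio $\lambda\ge2$, a timeout factor $M\in[1,\infty]$, and integers $b_1\le b_2\le\cdots$ with $2^{b_j}\ge j+1$. Note that $\sum_j4^{-b_j}<1$. At any moment, $b$ denotes $b_m$, where $m$ is the number of jobs released so far. Let $x_j(t)$ be the service that $\Meta$ has given to job $j$ by time $t$.

\smallskip
\noindent\textbf{Classes and scales.} For each job $j$ and integer $k\ge1$, let $\beta_{j,k}$ be an independent exponential random variable with rate $4b_j$. Define the truncation points
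\[
\theta_{j,0}:=0\qquad\text{and}\qquad\theta_{j,k}:=2^{k-1}\cdot\max\{1/2,\;1-\beta_{j,k}\}\;\in\;[2^{k-2},2^{k-1}).
\]
Job $j$ passes through \emph{classes} $k=0,1,2,\dots$, and it reaches class $k$ if and only if $p_j>\theta_{j,k}$. In class $k$ its \emph{scale} is the integer $c=k-\log w_j$, and we will have
\begin{equation}\label{eq:class}
x_j\;\le\;2^k\;=\;w_j2^c\;<\;4p_j.
\end{equation}

\noindent\textbf{Buckets.} For every \emph{level} $i\in\mathbb Z$ and scale $c\in\mathbb Z$ there is a first-in-first-out queue, called bucket $(i,c)$. It is \emph{full} if its jobs have total weight at least $256\,b\lambda^i$. We say that $(i',c')$ is \emph{above} $(i,c)$ if $i'>i$, or if $i'=i$ and $c'<c$.

\smallskip
\noindent\textbf{Tickets.} Let $\ell_j:=\lceil\log_\lambda w_j\rceil$. Job $j$ uses only the levels $\ell_j,\dots,\ell_j+2b_j$, so a job at level $i$ has weight at most $\lambda^i$. A \emph{ticket} of job $j$ for class $k$ names the bucket $(i,k-\log w_j)$, where $i$ is the lowest of these levels whose bucket is not full when the ticket is issued. If all of them are full, then $i=\ell_j+2b_j$ and the ticket is \emph{forced}.

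\begin{algorithm}[h]
\caption{The meta-algorithm $\Meta$}\label{alg:meta}
\SetKwProg{When}{when}{:}{}
\When{job $j$ is released}{
issue its ticket for class $0$ and append $j$ to the named bucket\;}
\When{$j$ is in class $k$, and $x_j$ reaches $\min\{p_j,\theta_{j,k+1}\}$ or $j$ has spent time $M2^k$ in this class (a timeout)}{
remove $j$ from its bucket\;
issue its ticket for class $k+1$, unless it already has one\;
\lIf{$p_j>\theta_{j,k+1}$}{move $j$ to class $k+1$ and append it to the named bucket}
\lElse{$j$ leaves the system}}
\When{the system is nonempty}{
let $j$ be the head of the topmost nonempty bucket, and let $k$ be its class\;
issue its ticket for class $k+1$, unless it already has one\;
serve $j$ at speed $v$ until the next event\;}
\end{algorithm}

Simultaneous events are handled one at a time, with jobs leaving a bucket in their order of entry, and the job to serve is selected afterwards. A \emph{moment} is any point of the execution, possibly between two simultaneous events. The state \emph{at time $t$} is the state after all events at that time. If $M=\infty$ there are no timeouts and $\Meta$ is non-clairvoyant as written. Section~\ref{sec:sizefree} explains how to implement timeouts.

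Fix any schedule on a machine of speed $v$, called the \emph{benchmark}, and let $\omega^*(t)$ be its unfinished weight at time $t$. In Section~\ref{sec:repetitions} we define when a level is \emph{sound}, and we show that few levels are unsound. Both theorems rest on the following lemma.

\begin{lemma}[Key Lemma]\label{lem:key}
Assume that $M=\infty$ or $\lambda\ge528\,b_n(\log M+4)$. If level $i$ is sound and some job is at a level greater than $i$ at time $t$, then $\omega^*(t)\ge\lambda^i$.
\end{lemma}

The matching upper bound on the weight held by $\Meta$ is simple. Call a ticket \emph{pending} if its holder is still in the bucket of its previous class.

\begin{lemma}\label{lem:weight}
The following hold at every moment.
\begin{enumerate}
\item[(a)] For each weight $w$, at most $3b$ jobs of weight $w$ hold pending tickets naming a given bucket.
\item[(b)] The jobs of a given scale at levels at most $i$ have total weight at most $528\,b_n\lambda^i$.
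\item[(c)] If $L$ is the highest occupied level, then the jobs in any $q$ consecutive classes have total weight $O(b_n(q+\log n)\lambda^L)$.
\end{enumerate}
\end{lemma}

\begin{proofof}{Lemma~\ref{lem:weight}}
(a) A pending ticket naming $(i,c)$ is held by the head of a bucket of scale $c-1$. The jobs of weight $w$ occupy at most $2b+1\le3b$ levels.

(b) Consider the last moment so far at which an unforced ticket naming $(i,c)$ was issued, if there is one. The jobs then in the bucket weighed less than $256\,b_n\lambda^i$. The recipient weighs at most $\lambda^i$. Summing (a) over the powers of two $w\le\lambda^i$, the holders of pending tickets naming the bucket weighed at most $6b_n\lambda^i$. Any other job $j$ now in the bucket came with a forced ticket, so $w_j\le\lambda^{i-2b_j}\le4^{-b_j}\lambda^i$, and these jobs weigh at most $\lambda^i$ in total. Hence the bucket weighs at most $264\,b_n\lambda^i$. Summing over levels at most doubles this.

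(c) Jobs of weight at most $\lambda^L/n$ contribute at most $\lambda^L$. The others have weights in $(\lambda^L/n,\lambda^L]$, so they occupy $O(q+\log n)$ scales. Apply (b) to each scale.
\end{proofof}

\subsection{Repetitions: A Full Bucket Hides Much Work}\label{sec:repetitions}

\noindent\textbf{Intuition.} A single waiting job may be almost finished, so holding it back proves nothing. Among many jobs that enter a bucket in succession, most have a fair amount of work left. Since $n$ is unknown, this can fail with constant probability early in the execution. Each level where it fails will cost a factor $\lambda$, so we bound an exponential moment of the number of such levels.

\smallskip
\noindent\textbf{Notation.} Consider the ticket of job $j$ for class $k$. It is \emph{used} if $p_j>\theta_{j,k}$. It is \emph{risky} if $k\ge1$ and $2^{k-2}<p_j<2^k$; each job has at most two risky tickets. For a risky ticket put $\beta_0:=(1-p_j/2^{k-1})^+<1/2$, so that it is used exactly when $\beta_{j,k}>\beta_0$. A risky ticket is \emph{bad} if $\beta_0<\beta_{j,k}<\beta_0+1/(32b_j)$, and it is \emph{wild} if $\beta_{j,k}>1/2$. By memorylessness,
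\begin{equation}\label{eq:prob}
\p[\text{bad}\mid\text{used}]=1-e^{-1/8}\le1/8,\qquad\text{and also}\qquad\p[\text{wild}]=e^{-2b_j}\le4^{-b_j}.
\end{equation}
Every used ticket that is neither bad nor wild satisfies
\begin{equation}\label{eq:left}
p_j-\theta_{j,k}\;\ge\;2^k/(64b_j).
\end{equation}
Indeed, if it is risky then $p_j-\theta_{j,k}\ge2^{k-1}(\beta_{j,k}-\beta_0)$. Otherwise $p_j\ge2^k$, while $\theta_{j,k}<2^{k-1}$.

The \emph{type} of a ticket is the triple $(i,c,w)$, where $(i,c)$ is the bucket it names and $w$ is its holder's weight. List the used risky tickets of each type in order of issue. Level $i$ is \emph{sound} if, over the whole execution,
\begin{enumerate}
\item no ticket naming a bucket of level $i$ is wild, and
\item in the list of each type $(i,c,w)$, any $u$ consecutive tickets include at most $(u+2b_j)/3$ bad ones, where $j$ holds the first of these tickets.
\end{enumerate}

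\begin{lemma}\label{lem:sound}
The number $R$ of unsound levels satisfies $\E[2^R]\le\exp\big(4\sum_{j\le n}4^{-b_j}\big)$.
\end{lemma}

\begin{proofof}{Lemma~\ref{lem:sound}}
The variable $\beta_{j,k}$ has no effect until job $j$ has received its ticket for class $k$. We reveal it just after that ticket is issued. It is then independent of the past, including the ticket's type.

We keep a collection of accounts, each labeled by a type. Let $Y_i$ be the total value of the accounts of level $i$, which is initially $0$. Suppose job $j$ receives a risky ticket of type $(i,c,w)$. If $Y_i\ge1$ we do nothing. Otherwise we open an account of this type with value $4^{-b_j}$. We then multiply all accounts of this type by $4$ if the ticket is bad, by $1/2$ if it is used and not bad, and by $1$ if it is unused. Finally, if the ticket is wild, we open one more account of this type with value $1$.

By~\eqref{eq:prob} the multiplier has expectation at most $1$, because $4\cdot\frac18+\frac12\cdot\frac78<1$. So $Y_i$ grows by at most $2\cdot4^{-b_j}$ in conditional expectation, and no other level changes. Let $Z:=\prod_i(1+Y_i)$. Dividing $Z$ by the product of $1+2\cdot4^{-b_j}$ over the risky tickets issued so far gives a supermartingale that starts at $1$. Each job has at most two risky tickets, so at the end $\E[Z]\le\exp(4\sum_j4^{-b_j})$.

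If $Y_i<1$ at the end, then $Y_i<1$ throughout. In this case no ticket of level $i$ is wild. Moreover, if $u$ consecutive tickets in a list of level $i$ include $h$ bad ones, then the account opened for the first of them reaches the value $4^{-b_j}4^h2^{-(u-h)}$. This is less than $1$, so $3h<u+2b_j$. Thus level $i$ is sound, and we conclude that $2^R\le Z$.
\end{proofof}

\begin{lemma}\label{lem:surplus}
Suppose level $i$ is sound and bucket $(i,c)$ is full at moment $\tau$. Its set $Q$ of jobs satisfies
\[
\sum_{j\in Q}\big(\min\{p_j,w_j2^c\}-x_j(\tau)\big)\;\ge\;2\lambda^i2^c.
\]
\end{lemma}

\begin{proofof}{Lemma~\ref{lem:surplus}}
Let $b$ have its value at moment $\tau$. Call a job of $Q$ \emph{good} if it is not the head of the bucket and the ticket it entered with is not bad.

Fix a weight $w$ shared by $u\ge1$ jobs of $Q$, and let $\tau_0$ be the moment at which the first of them entered. Jobs of weight $w$ leave the bucket in their order of entry, since only the head is served and they all have the same timeout. So every job of weight $w$ that entered between $\tau_0$ and $\tau$ is in $Q$.

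The used risky tickets of type $(i,c,w)$ issued between $\tau_0$ and $\tau$ are consecutive in their list. Each belongs to a job of $Q$ or is still pending, so by Lemma~\ref{lem:weight}(a) there are at most $u+3b$ of them. By soundness, at most $u/3+2b$ are bad. At most $3b+1\le4b$ of the $u$ jobs received their ticket before $\tau_0$, and these include the head if it has weight $w$. Hence at least $2u/3-6b$ of the $u$ jobs are good. Summing over the powers of two $w\le\lambda^i$, the good jobs weigh at least
\[
\tfrac23\cdot256\,b\lambda^i-12\,b\lambda^i\;\ge\;128\,b\lambda^i.
\]
A good job $j$ has not been served in its current class $k$, so $x_j(\tau)\le\theta_{j,k}<2^{k-1}$. By~\eqref{eq:left} and $2^k=w_j2^c$, it contributes at least $w_j2^c/(64b)$ to the sum. The other terms are nonnegative, and the lemma follows.
\end{proofof}

\subsection{Critical Scaling: Proof of Lemma~\ref{lem:key}}

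\noindent\textbf{Notation.} Fix the level $i$ and the time $t$. A job is \emph{light} if its weight is at most $\lambda^i$, and \emph{heavy} otherwise. Heavy jobs are always at levels greater than $i$. A scale $c$ is \emph{rich} if bucket $(i,c)$ is full at some moment $\tau\le t$, and throughout $(\tau,t)$ the machine is serving buckets above $(i,c)$. Otherwise the scale is \emph{poor}. The \emph{critical} scale is the largest rich scale. If all scales are poor it is $-\infty$, and we regard $(i,-\infty)$ as lying between levels $i$ and $i+1$.

\smallskip
\noindent\textbf{Intuition.} We look at the final interval in which the machine works at or above the critical bucket. The poor scales show that it spends little time on any light job in this interval. The rich scale shows that much work is left over. The benchmark cannot finish that work by postponing only a small weight of light jobs.

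\begin{proofof}{Lemma~\ref{lem:key}}
Let $T$ be the set of jobs that are released and unfinished in the benchmark at time $t$. Suppose for contradiction that $\omega^*(t)<\lambda^i$, so that all jobs of $T$ are light.

Let $c$ be the critical scale. Let $s\le t$ be the smallest time such that throughout $(s,t)$ the machine is serving $(i,c)$ or buckets above it. Call a job \emph{old} if it was released before $s$. Just before $s$, all jobs in the system are in buckets below $(i,c)$, and in particular they are light.

\begin{claim}\label{clm:poor}
If a light job is in bucket $(i',c')$ with $i'>i$ at some time $t'\in[s,t]$, then $c'\le c$.
\end{claim}

We finish the proof of the lemma first, and prove the claim afterwards.

\smallskip
\noindent\textbf{Case (1): (All scales are poor).} Let $S$ be the set of jobs that occupy a level greater than $i$ at some time in $[s,t]$. By Claim~\ref{clm:poor} they are all heavy, so none is old. They receive all the service during $(s,t)$, and one of them has $x_j(t)<p_j$. Hence $\sum_{j\in S}p_j>v(t-s)$. The benchmark therefore cannot finish all of $S$ by time $t$, and $T$ contains a heavy job. This is a contradiction.

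\smallskip
\noindent\textbf{Case (2): (Scale $c$ is rich and all larger scales are poor).} Let $\tau$ be a moment witnessing that $c$ is rich; note that $\tau\ge s$. Let $Q$ be the set of jobs in bucket $(i,c)$ at that moment, and let $S$ consist of $Q$ and all jobs served during $(s,t)$.

By Claim~\ref{clm:poor} and the choice of $s$, light jobs are served during $(s,t)$ only at scales at most $c$. So no job of $Q$ is served during $(\tau,t)$: bucket $(i,c)$ is not served then, and a job that leaves it has a larger scale from then on. Define
\[
y_j:=\min\{p_j,w_j2^c\}\ \text{ for }j\in Q,\qquad y_j:=x_j(t)\ \text{ for }j\in S\setminus Q.
\]
Then $y_j\le p_j$ for all $j\in S$, and by~\eqref{eq:class} we have $y_j\le w_j2^c$ for all light $j\in S$. Lemma~\ref{lem:surplus} gives
\begin{equation}\label{eq:rich}
\sum_{j\in S}y_j\;\ge\;\sum_{j\in S}x_j(t)+2\lambda^i2^c\;\ge\;v(t-s)+2\lambda^i2^c.
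\end{equation}
Let $h_j:=\min\{y_j,(s-r_j)^+\}$, which bounds the benchmark's head start on job $j$. The benchmark completes each $j\in S\setminus T$ by time $t$, so it gives $j$ at least $y_j-h_j$ service during $(s,t)$. Therefore
\begin{equation}\label{eq:poor}
\sum_{j\in S}y_j\;\le\;v(t-s)+\omega^*(t)\,2^c+\sum_{j\in S}h_j.
\end{equation}
Inequalities~\eqref{eq:rich} and~\eqref{eq:poor} contradict $\omega^*(t)<\lambda^i$ once we show that $\sum_{j\in S}h_j\le\lambda^i2^c$. Only old jobs contribute to this sum.

Suppose first that $M=\infty$. Then a job changes buckets only as a result of being served. Buckets below $(i,c)$ are not served during $(s,t)$, so the only old job that can belong to $S$ is the one served just before $s$. It is light, so its term is at most $\lambda^i2^c$.

Now suppose that $M<\infty$. Take an old job $j\in S$, and let $c'$ be its scale just before $s$. Scales never decrease and $j$ is light, so $c'\le c$. Its bucket was below $(i,c)$, so its level was at most $i-1$. Summing the timeouts of its classes gives $s-r_j\le2Mw_j2^{c'}$. By Lemma~\ref{lem:weight}(b),
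\[
\sum_{j\in S}h_j\;\le\;528\,b_n\lambda^{i-1}\sum_{c'\le c}\min\{2^c,\,2M2^{c'}\}\;\le\;528\,b_n(\log M+4)\,\lambda^{i-1}2^c\;\le\;\lambda^i2^c.
\]
This completes Case (2).
\end{proofof}

\begin{proofof}{Claim~\ref{clm:poor}}
Let $j$ be the job, and suppose that $c'>c$. Let $\tau'$ be the moment at which its ticket naming $(i',c')$ was issued. Since $\ell_j\le i<i'$, bucket $(i,c')$ was full at that moment.

From $\tau'$ until $t'$, job $j$ sits in buckets above $(i,c')$. This is clear once it has entered $(i',c')$. If it did not enter immediately, then the ticket was issued when $j$ was selected for service. Its bucket was then the topmost nonempty one, and hence above the full bucket $(i,c')$.

So the machine serves buckets above $(i,c')$ throughout $(\tau',t')$. The same holds throughout $(t',t)$, because $t'\ge s$ and $(i,c)$ is above $(i,c')$. Thus $c'$ is rich, contrary to the choice of $c$.
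\end{proofof}

\section{Scheduling with No Advance Information}\label{sec:main}

\subsection{The Algorithm}

Run $\Meta$ with $v=1$, $\lambda=2$, $M=\infty$ and $b_j=\lceil\log(j+1)\rceil$. These choices do not depend on the instance. A job leaves the system exactly when it completes. When $x_j$ reaches $\theta_{j,k+1}$, the algorithm evaluates the test $p_j>\theta_{j,k+1}$ by observing whether $j$ has completed.

\subsection{Proof of Theorem~\ref{thm:main}}

Take an optimal schedule as the benchmark, and let $\omega(t)$ be the unfinished weight of the algorithm. Consider a time $t$ with $\omega(t)>0$, and let $L$ be the highest occupied level. At least one of the $R+1$ levels $L-1,\dots,L-1-R$ is sound, so Lemma~\ref{lem:key} gives $\omega^*(t)\ge2^{L-1-R}$. By~\eqref{eq:class}, every class lies in $[0,\log P+2)$. Lemma~\ref{lem:weight}(c) now yields
\[
\omega(t)\;\le\;O(\log n\cdot\log(nP))\cdot2^L\;\le\;O(\log n\cdot\log(nP))\cdot2^R\cdot\omega^*(t).
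\]
The function $\omega^*$ is deterministic, and $\E[2^R]\le e^4$ by Lemma~\ref{lem:sound}. Taking expectations and integrating over $t$ proves the theorem.\hfill$\Box$

\section{Removing the Dependence on Job Sizes}\label{sec:sizefree}

\subsection{The Algorithm}

Given $N\ge n$, set
\[
v=1-\frac1{8N^2},\qquad M=8N^3,\qquad b_j=b=\lceil2\log N\rceil\ \text{ for all }j\le N,\qquad\lambda=528\,b\,(\log M+4).
\]
Thus $\lambda=O(\log^2N)$. We simulate $\Meta$ on a $v$ fraction of the machine. In addition, every unfinished job receives \emph{background} service at rate $1/M$, which is feasible because $n/M\le1-v$. Background service does not count towards $x_j$. If a job really completes while it is still in the simulated system, we learn its size and continue the simulation, leaving any time allotted to that job idle.

This is a non-clairvoyant algorithm. When $j$ times out of class $k$, it has either completed or received background service at least $2^k>\theta_{j,k+1}$. When $x_j$ reaches $\min\{p_j,\theta_{j,k+1}\}$, it has either completed or received service at least $\theta_{j,k+1}$. In each case we know whether $p_j>\theta_{j,k+1}$, and if this fails then $j$ has completed. In particular, the flow time of $j$ is at most the time $F_j$ that it spends in the simulated system.

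\subsection{Proof of Theorem~\ref{thm:sizefree}}

\noindent\textbf{Intuition.} Timeouts tie the class of a job to the time since its release. For a large part of its stay, that time is within a factor $2N$ of the time since the most recent release of any job. So at each time only $O(\log N)$ classes matter.

\smallskip
If job $j$ is in class $k$ at time $t$, then the timeouts and~\eqref{eq:class} give
\begin{equation}\label{eq:age}
t-r_j\;\le\;2M2^k\;<\;8Mp_j.
\end{equation}
We consider two cases.

\smallskip
\noindent\textbf{Case (1): (Some level is unsound).} By Lemma~\ref{lem:sound}, this happens with probability at most $\E[2^R]-1\le\exp(4/N^3)-1\le8/N^3$. By~\eqref{eq:age}, the cost never exceeds $8M\sum_jw_jp_j\le64N^3\cdot\OPT$. So this case contributes $O(\OPT)$ to the expected cost.

\smallskip
\noindent\textbf{Case (2): (All levels are sound).} Take the schedule of Lemma~\ref{lem:slow} as the benchmark. Let $g(t)$ be the time elapsed at $t$ since the most recent release. Say that a job $j$ in the simulated system is \emph{counted} at time $t$ if
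\[
p_j\;\le\;t-r_j\;\le\;2N\,g(t),
\]
and let $\widehat\omega(t)$ be the weight of the counted jobs.

During the stay of $j$, the first inequality fails for time at most $p_j$. The second fails only within time $F_j/(2N)$ after one of the $n$ releases, and hence for total time at most $F_j/2$. So $j$ is counted for time at least $F_j/2-p_j$, and
\begin{equation}\label{eq:counted}
\sum_jw_jF_j\;\le\;2\sum_jw_jp_j+2\int_0^\infty\widehat\omega(t)\,dt.
\end{equation}
Since $g(t)\le t-r_j$, inequalities~\eqref{eq:age} and~\eqref{eq:class} show that the class $k$ of a counted job satisfies $g(t)/(2M)\le2^k\le8N\,g(t)$. The counted jobs therefore lie in $O(\log N)$ consecutive classes. Let $L$ be the highest occupied level. Applying Lemma~\ref{lem:weight}(c), and then Lemma~\ref{lem:key} with $i=L-1$, we get
\[
\widehat\omega(t)\;\le\;O(\log^2N)\cdot\lambda^L\;\le\;O(\log^2N)\cdot\lambda\cdot\omega^*(t)\;=\;O(\log^4N)\cdot\omega^*(t).
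\]
Since $\int\omega^*(t)\,dt\le25\cdot\OPT$, inequality~\eqref{eq:counted} bounds the cost in this case by $O(\log^4N)\cdot\OPT$. This proves the theorem.\hfill$\Box$

\appendix

\section{Missing Proof in Section~\ref{sec:prelim}}\label{app:slow}

We use the classical feasibility condition for preemptive scheduling~\cite{Horn74}. Deadlines $d_j>r_j$ can all be met on a machine of speed $v$ if and only if, for all $s<t$, the jobs with $s\le r_j$ and $d_j\le t$ have total size at most $v(t-s)$.

\begin{proofof}{Lemma~\ref{lem:slow}}
Fix an optimal unit-speed schedule with completion times $C_j$. A \emph{block} is an interval $[aD,(a+1)D)$, where $a$ is an integer and $D$ is an integer power of $N$. Job $j$ \emph{fits} this block if $p_j\le2ND$ and the schedule gives it at least $D/(4N)$ service within the block. If the jobs that fit a block take up at least half of it, the block \emph{picks} a lightest one. Let $d_j$ be the maximum of $C_j$ and the values $(a+2)D$ over all blocks that pick $j$.

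We first bound the cost of these deadlines. A block that picks $j$ has $C_j\ge aD$, so it raises $w_jd_j$ by at most $2Dw_j$. By the choice of $j$, this is at most four times the weighted service that the fitting jobs receive within the block. A job can fit a block only if $p_j/(2N)\le D\le4Np_j$. Since $8N^2\le N^5$, this allows at most six values of $D$. Hence
\[
\sum_jw_j(d_j-r_j)\;\le\;\OPT+24\sum_jw_jp_j\;\le\;25\cdot\OPT.
\]

To check feasibility, fix $s<t$ and let $S$ be the set of jobs with $s\le r_j$ and $d_j\le t$. The optimal schedule runs these jobs entirely within $[s,t]$. Choose the power $D$ of $N$ with $2D\le t-s<2ND$, and consider the last block $[aD,(a+1)D)$ contained in $[s,t]$. Note that $(a+2)D>t$.

If this block picks a job, then that job is not in $S$, and it receives at least $D/(4N)$ service within the block. Otherwise the fitting jobs take up less than $D/2$ of the block. Every job of $S$ has size less than $2ND$, so those that do not fit take up at most $n\cdot D/(4N)\le D/4$. In both cases at least $D/(4N)$ of the block is not spent on $S$. Therefore
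\[
\sum_{j\in S}p_j\;\le\;(t-s)-\frac{D}{4N}\;\le\;\Big(1-\frac1{8N^2}\Big)(t-s),
\]
and the deadlines can be met at the slower speed.
\end{proofof}

\end{document}
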